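\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\partial}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title{The exact onset of symmetry breaking for Neumann problems
with exponential or critical growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the optimal constant in the Moser--Trudinger--Onofri inequality on the unit disk of $\R^2$, without boundary conditions, for every H\'enon weight $|x|^\alpha$, $\alpha\ge0$. We do the same for the Sobolev and logarithmic Sobolev inequalities, both on the weighted disk and on the unit ball of $\R^3$, the critical exponent included. In each case the constant is given by the first positive Neumann eigenvalue. It follows that the extremals of the associated variational problems are radial exactly up to the parameter at which the radial solution becomes linearly unstable. For $\alpha=0$ this locates the transition for the minimizers of the Keller--Segel free energy in the disk, and for the least energy solutions of the Lin--Ni--Takagi problem in two-- and three--dimensional balls.
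\end{abstract}

\section{Introduction}

Let $B$ be the unit disk of $\R^2$ and let $\alpha\ge0$. We write $|B|_\alpha=\int_B|x|^\alpha dx$ and $d\mu=|x|^\alpha dx/|B|_\alpha$. For $0<\gamma<4\pi$ we study
\begin{equation}\label{P}
S(\alpha,\gamma)=\sup_{u\in H^1(B)}\left\{\log\int_Be^u\,d\mu-\int_Bu\,d\mu-\frac1{2\gamma}\int_B|\nabla u|^2dx\right\}.
\end{equation}
The supremum is attained, because by \cite{CY} functions with zero mean satisfy $\log\int_Be^udx\le\frac1{8\pi}\int_B|\nabla u|^2dx+C$. A maximizer with $\int_Be^ud\mu=1$ solves
\begin{equation}\label{mf}
-\Delta u=\frac{\gamma}{|B|_\alpha}|x|^\alpha(e^u-1)\ \text{ in }B,\qquad\de_\nu u=0\ \text{ on }\de B.
\end{equation}
For $\alpha=0$ this is the stationary Keller--Segel system with mass $\gamma$. The companion problem with power growth, in the unit ball of $\R^N$, is
\begin{equation}\label{Pp}
\sup\left\{\int_B|x|^\alpha|u|^pdx:\ u\in H^1(B),\ \int_B\big(|\nabla u|^2+\lambda|x|^\alpha u^2\big)dx=1\right\},
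\end{equation}
with $p>2$ and $\lambda>0$. For $\alpha=0$ its maximizers are multiples of the least energy solutions of Lin, Ni and Takagi \cite{LNT}. We ask for which values of the parameters the maximizers of \eqref{P} and \eqref{Pp} are radial.

For H\'enon weights this question was raised by Smets, Su and Willem \cite{SSW}, under Dirichlet conditions. Secchi and Serra \cite{SS} took it up for the growth $e^{\gamma u^2}$ in the disk, and asked whether some ``bifurcation point'' separates radial from nonradial maximizers. Problems of this kind in $H^1(B)$ were then considered by Gazzini and Serra \cite{GS} and by Bonheure, Serra and Tarallo \cite{BST}. A standard way to break the symmetry, used in \cite{SSW,SS}, is to show that the radial extremal is unstable. This bounds the threshold from one side only: a stable radial solution could still be beaten by a nonradial function far away from it.

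In the opposite direction, the maximizers of \eqref{P} and \eqref{Pp} with $\alpha=0$ are known to be constant when the parameter is small. See \cite{SeSu} for the exponential case, \cite{LNT} for subcritical powers and \cite{Zhu} for the critical power in $\R^3$. Explicit ranges were obtained by Horstmann and Lucia \cite{HL} with isoperimetric methods, and by Dolbeault and Kowalczyk \cite{DK} with Bochner type identities on convex domains. To our knowledge, all these ranges stop short of the instability threshold. The best known problems in which the gap has been closed are those on the sphere \cite{On,BV,Be} and the Caffarelli--Kohn--Nirenberg inequalities \cite{DEL}. They have a conformal structure which the Neumann problem in a flat ball lacks.

In this paper we close the gap in the two cases
\[
\text{(A)}\quad N=2,\ \alpha\ge0;\qquad\qquad\text{(B)}\quad N=3,\ \alpha=0.
\]
In the statements, $\|\cdot\|_p$ is the norm of $L^p(\mu)$ and $\Lambda$ is the first positive Neumann eigenvalue of $-\Delta\varphi=\Lambda|x|^\alpha\varphi$ in $B$. We set
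\[
\gamma^*=\Lambda|B|_\alpha,\qquad\beta=1+\frac\alpha2 .
\]
In case (A), separation of variables gives $\gamma^*=\pi\beta\,(j'_{1/\beta})^2$, where $j'_\nu$ is the first positive zero of the derivative of the Bessel function $J_\nu$. For the unweighted disk, $\gamma^*\approx10.65$.

\begin{theorem}\label{exp}
Let $N=2$ and $\alpha\ge0$. For every $u\in H^1(B)$,
\begin{equation}\label{onofri}
\log\int_Be^u\,d\mu-\int_Bu\,d\mu\le\frac1{2\gamma^*}\int_B|\nabla u|^2dx.
\end{equation}
The constant is optimal, and equality holds only for constant functions.
\end{theorem}

As $\alpha\to+\infty$ we have $\gamma^*\to2\pi$, and \eqref{onofri} turns into the Lebedev--Milin inequality on the circle.

\begin{theorem}\label{sob}
Let $2<p<\infty$ in case {\rm(A)}, or $2<p\le6$ in case {\rm(B)}. For every $u\in H^1(B)$,
\begin{equation}\label{sobolev}
\|u\|_p^2-\|u\|_2^2\le\frac{p-2}{\gamma^*}\int_B|\nabla u|^2dx,
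\end{equation}
with equality only for constant functions. In both cases, moreover,
\begin{equation}\label{lsi}
\int_Bu^2\log\frac{u^2}{\|u\|_2^2}\,d\mu\le\frac2{\gamma^*}\int_B|\nabla u|^2dx.
\end{equation}
The constants are optimal.
\end{theorem}

These inequalities answer the symmetry question completely.

\begin{theorem}\label{main}
{\rm(i)} In case {\rm(A)}, the maximizers of \eqref{P} are the constants if $\gamma\le\gamma^*$. No maximizer is radial if $\gamma^*<\gamma<4\pi$.

{\rm(ii)} For $N,\alpha,p$ as in Theorem \ref{sob}, the maximizers of \eqref{Pp} are constant if $\lambda\le\Lambda/(p-2)$. No maximizer is radial if $\lambda>\Lambda/(p-2)$.
\end{theorem}

Thus for these problems the bifurcation point exists for every $\alpha$, and it is the one detected by the second variation. We stress that the results concern $H^1(B)$. The Dirichlet problems of \cite{SSW,SS} are not treated here.

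The proof is not perturbative. We project Pohozaev type identities on the first spherical harmonic of each sphere $|x|=r$, which gives local versions of the obstruction of Kazdan and Warner \cite{KW}. The resulting system of ordinary differential equations is not closed. However, for a nonradial maximizer its error terms are covariances of monotone functions of the angle, so they have a sign. This is enough to reach a contradiction at the threshold.

Section 2 contains the monotonicity properties that we need. In Section 3 we prove \eqref{onofri}, and in Section 4 we prove \eqref{sobolev} for $N=3$, $p=6$. In Section 5 we deduce all lower exponents and complete the proofs of the three theorems.

\section{Monotonicity properties of nonradial maximizers}

We use the variables $\tau=\log r\in(-\infty,0]$, where $r=|x|$, and $\theta\in[0,\pi]$, the angle between $x$ and $e_1$. We put $\Sigma=(-\infty,0)\times(0,\pi)$. For functions of $\tau$, a prime stands for $d/d\tau$. Let
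\[
\mathcal D=\Big(\frac d{d\tau}+N-1\Big)\Big(\frac d{d\tau}-1\Big).
\]
The eigenvalue $\Lambda$ has an eigenfunction $\psi(\tau)\cos\theta$, where $\psi$ is positive and nondecreasing, $\psi=O(r)$, and
\begin{equation}\label{psi}
\mathcal D\psi+\Lambda r^{2\beta}\psi=0,\qquad\psi'(0)=0,\qquad\psi'<\psi.
\end{equation}
The last inequality holds because $r^{N-1}(\psi-\psi')$ is increasing and vanishes at $-\infty$. The test functions $x_1$ and $x_1(1-r^2/3)$ give, respectively,
\begin{equation}\label{bounds}
\Lambda<\alpha+4,\ \ \gamma^*<4\pi\ \text{ in case (A)},\qquad\Lambda\le\tfrac{360}{83}<4.4\ \text{ in case (B)}.
\end{equation}

A maximizer of \eqref{Pp} has constant sign, and we take it positive. After normalization, the maximizers of \eqref{P} and \eqref{Pp} belong to $C^2(\overline B)$, are smooth away from the origin, and solve a problem of the form
\begin{equation}\label{eq}
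-\Delta u=|x|^\alpha f(u)\ \text{ in }B,\qquad\de_\nu u=0\ \text{ on }\de B
\end{equation}
(see \cite{Wang} for the regularity when $N=3$, $p=6$). By scaled interior estimates, $u-u(0)$ and all its derivatives in $(\tau,\theta)$ are $O(r)$. Set
\[
L=-\Delta-|x|^\alpha f'(u),\qquad Q(\chi)=\int_B\big(|\nabla\chi|^2-|x|^\alpha f'(u)\chi^2\big)dx.
\]
The second order condition says that $Q\ge0$ on a hyperplane of $H^1(B)$, namely $\int_Be^u\chi\,d\mu=0$ for \eqref{P} and $\int_Bu^{p-1}\chi\,d\mu=0$ for \eqref{Pp}.

\begin{lemma}\label{radial}
A radial maximizer of \eqref{P} or \eqref{Pp} is constant.
\end{lemma}

\begin{proof}
Let $\chi=r^{-\beta}u_\tau\cos\theta\in H^1_0(B)$. Differentiating the radial equation we find $L\chi=(1-\beta^2)r^{-2}\chi$, so $Q(\chi)\le0$. On the other hand $Q\ge0$ on all functions $h(r)\cos\theta$. Hence $\chi$ minimizes $Q$ among them and satisfies the natural boundary condition, which reads $u_{\tau\tau}=0$ at $r=1$. Then $f(u)=u_\tau=0$ at $r=1$, and $u$ is constant by uniqueness for the Cauchy problem.
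\end{proof}

Until the end of Section 4 we work at the threshold, with
\[
f(u)=\Lambda(e^u-1)\ \text{ in case (A)},\qquad f(u)=\lambda(u^5-u),\ \ \lambda=\Lambda/4,\ \text{ in case (B)}.
\]

\begin{proposition}\label{setup}
Suppose that some nonconstant function fails to satisfy the strict inequality in \eqref{onofri} (case {\rm(A)}), or in \eqref{sobolev} with $p=6$ (case {\rm(B)}). Then \eqref{eq} has a solution $u=u(\tau,\theta)$, positive in case {\rm(B)}, such that
\[
v:=-u_\theta>0\qquad\text{for }\tau\le0,\ 0<\theta<\pi.
\]
Moreover $Q\ge0$ on $H^1_0(B)$, and $Q$ is positive definite there in case {\rm(A)}.
\end{proposition}

\begin{proof}
Problem \eqref{P} with $\gamma=\gamma^*$ has a maximizer by \eqref{bounds}. In case (B), the infimum of $\int_B(|\nabla u|^2+\lambda u^2)dx\big/(\int_Bu^6dx)^{1/3}$ is attained as soon as it is smaller than $2^{-2/3}S_3$, where $S_3=3(\pi/2)^{4/3}$ is the Sobolev constant \cite{Wang}. Constants give the value $\lambda|B|^{2/3}<2.9$, while $2^{-2/3}S_3>3.4$.

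So in both cases the assumption yields a nonconstant maximizer. By spherical symmetrization (see \cite{SW}) we may take it to depend only on $(\tau,\theta)$, with $v\ge0$. By Lemma \ref{radial}, $v\not\equiv0$. With $W=r^{2\beta}f'(u)$ we have
\begin{equation}\label{eqv}
v_{\tau\tau}+v_{\theta\theta}+(N-2)\Big(v_\tau+\cot\theta\,v_\theta-\frac v{\sin^2\theta}\Big)+Wv=0,\qquad v_\tau(0,\cdot)=0.
\end{equation}
The strong maximum principle and Hopf's lemma give $v>0$.

In case (A) we use Bandle's eigenvalue estimate \cite{Ba,Su}: if $V\in C^2(\overline B)$ is positive, $-\Delta\log V\le V$ and $\int_BV\,dx<4\pi$, then $\int_BV\chi^2dx<\int_B|\nabla\chi|^2dx$ for all nonzero $\chi\in H^1_0(B)$. It applies to $V=\Lambda(|x|^2+\varepsilon)^{\alpha/2}e^u$ for small $\varepsilon>0$, because $\int_B\Lambda|x|^\alpha e^udx=\gamma^*<4\pi$. Since $V\ge|x|^\alpha f'(u)$, the form $Q$ is positive definite on $H^1_0(B)$.

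In case (B) we follow Casten and Holland \cite{CH}. Since $Lu_{x_i}=0$, the functions $u_{x_i}$ are $Q$--orthogonal to $H^1_0(B)$, and
\[
\sum_iQ(u_{x_i})=\frac12\int_{\de B}\de_\nu|\nabla u|^2=-\int_{\de B}|\nabla u|^2<0.
\]
If $Q$ took a negative value on $H^1_0(B)$, it would be negative definite on a two--dimensional space. This contradicts the second order condition.
\end{proof}

From now on $u$ is the solution given by Proposition \ref{setup}. Our aim is to show that it cannot exist. We first look at its behavior along rays.

\begin{lemma}\label{rays}
The following inequalities hold in $\Sigma$:
\[
u_\tau+2\beta>0,\ \ v_\tau\ge0\ \text{ in case {\rm(A)}},\qquad u_\tau+\tfrac12u>0,\ \ v_\tau+\tfrac12v>0\ \text{ in case {\rm(B)}}.
\]
In both cases $W_{\tau\theta}<0$ in $\Sigma$.
\end{lemma}

\begin{proof}
\emph{Case} (A). The function $\zeta=u_\tau+\frac\Lambda{2\beta}(1-r^{2\beta})$ belongs to $H^1_0(B)$, and
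\[
L\zeta=|x|^\alpha f'(u)\Big(2\beta-\frac\Lambda{2\beta}(1-r^{2\beta})\Big)\ge0,
\]
because $\Lambda<2\beta+2\le4\beta^2$. Since $Q$ is positive definite on $H^1_0(B)$, we get $\zeta\ge0$, whence $u_\tau>-2\beta$. In the upper half disk we then have
\[
Lv_\tau=|x|^\alpha f'(u)(2\beta+u_\tau)v\ge0,
\]
and $v_\tau$ vanishes on the boundary. Hence $v_\tau\ge0$, and $W_{\tau\theta}=-W[(2\beta+u_\tau)v+v_\tau]<0$.

\emph{Case} (B). Let $\mathcal K$ be the cone of nonnegative continuous functions on $\overline B$ which depend only on $(r,\theta)$ and are nonincreasing in $\theta$. It is closed under products. Suppose that $(-\Delta+c(r))h\in\mathcal K$ with $c>-\pi^2$, and that $h|_{\de B}$ is a nonnegative nonincreasing function of $\theta$. Then $h\in\mathcal K$, by the maximum principle applied to $h$ and to the differences between $h$ and its reflections in planes through the origin. Define
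\[
b=\frac{(1-r^2)(10-r^2)}{20},\qquad c_0=-\frac2r\frac{db}{dr}=2.2-0.4r^2.
\]
Then $0\le b<\frac12$ for $0<r\le1$. Since $2\lambda<2.2$ by \eqref{bounds},
\[
c_1:=-\Delta b-c_0b-2\lambda=2.2-2\lambda+0.41r^2-0.33r^4+0.02r^6>0.
\]
Let $u_0=0$, and let $u_{k+1}$ solve $(-\Delta+\lambda)u_{k+1}=\lambda u_k^5$ in $B$, with $u_{k+1}=u$ on $\de B$. We claim that $u_k$, $u-u_k$ and $\zeta_k=\de_\tau u_k+bu_k$ belong to $\mathcal K$.

This is clear for $k=0$. If it holds for $k$, then $u_k^5$ and $u^5-u_k^5=(u-u_k)\sum_{i=0}^4u^iu_k^{4-i}$ are in $\mathcal K$, hence so are $u_{k+1}$ and $u-u_{k+1}$. Since $\de_\nu u=0$, the boundary values of $\zeta_{k+1}$ equal $\lim_{r\to1}(u-u_{k+1})/(1-r)$. They are therefore nonnegative and nonincreasing in $\theta$. Finally,
\[
(-\Delta+\lambda-c_0)\zeta_{k+1}=\lambda u_k^4\big(5\zeta_k+(2-4b)u_k\big)+c_1u_{k+1}\in\mathcal K,
\]
and the claim follows.

The sequence $u_k$ is increasing and converges in $C^1(\overline B)$ to a solution $\underline u\le u$ of the equation, with the same boundary values as $u$. If $d=u-\underline u\not\equiv0$, then $Q(d)=\lambda\int_Bd\,(u^5-\underline u^5-5u^4d)\,dx<0$, against Proposition \ref{setup}. Hence $u_\tau+bu\in\mathcal K$. This means that $u_\tau+bu\ge0$ and $v_\tau+bv\ge0$, which gives the stated inequalities. They imply $W_{\tau\theta}<0$, because $W_\theta=-20\lambda(r^{1/2}u)^3(r^{1/2}v)$.
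\end{proof}

The next lemma is a monotone likelihood ratio property. It is the source of the signs in Sections 3 and 4.

\begin{lemma}\label{mlr}
For every $\tau<0$ the function $\omega=v_\tau/v$ is strictly decreasing in $\theta\in(0,\pi)$. In case {\rm(B)} the same is true of $u_\tau/u$.
\end{lemma}

\begin{proof}
Let $h=v$, or $h=u$ in case (B), and put $\ell=\log\big((r\sin\theta)^{(N-2)/2}h\big)$. In this proof the differential operators are the flat ones of the $(\tau,\theta)$ plane. By \eqref{eqv} and \eqref{eq},
\[
\Delta\ell+|\nabla\ell|^2=-V+c(\theta)
\]
for some function $c$, where $V=W$ if $h=v$ and $V=\lambda r^2(u^4-1)$ if $h=u$. In both cases $V_{\tau\theta}<0$ by Lemma \ref{rays}. We apply $\de_\tau\de_\theta$ and use the identity $\nabla\ell_\tau\cdot\nabla\ell_\theta=\ell_{\tau\theta}\Delta\ell$. The result is
\[
\operatorname{div}\big(e^{-2\ell}\nabla\xi\big)=-V_{\tau\theta}>0,\qquad\xi=e^{2\ell}\ell_{\tau\theta}=(r\sin\theta)^{N-2}(hh_{\tau\theta}-h_\tau h_\theta).
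\]
So $\xi$ has no interior maximum. It is continuous on $\overline\Sigma$ and tends to $0$ as $\tau\to-\infty$. It vanishes for $\theta=0,\pi$, and also for $\tau=0$, where $h_\tau=h_{\tau\theta}=0$. Hence $\xi<0$ in $\Sigma$.
\end{proof}

\section{The exponential problem in the unit disk}

In this section we rule out $u$ in case (A), where the equation reads $u_{\tau\tau}+u_{\theta\theta}+r^{2\beta}f(u)=0$. For each $\tau$ we consider the positive measure $dm=v\sin\theta\,d\theta$ on $(0,\pi)$. Integration by parts gives
\[
\int G'(u)\,dm=\int_0^\pi G(u)\cos\theta\,d\theta
\]
for every smooth $G$. We define
\[
\phi=\int dm,\quad\Phi=\int f(u)\,dm,\quad Z=\int u_\tau\,dm,\quad A=\frac12\int_0^\pi(u_\tau^2-u_\theta^2)\cos\theta\,d\theta,
\]
and $E=r^{2\beta}\Phi$. The boundary condition gives $\phi'(0)=Z(0)=0$, and Lemma \ref{rays} gives $\phi'\ge0$.

Projecting the equation on $\cos\theta$, and recalling that $f'=f+\Lambda$, we obtain
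\begin{equation}\label{phi}
\phi''-\phi=-r^{2\beta}\int f'(u)\,dm=-\Lambda r^{2\beta}\phi-E.
\end{equation}
As for $\psi$, it follows that $\phi'<\phi$. Hence $\phi(0)r\le\phi\le Cr$. Comparing \eqref{phi} with \eqref{psi} we find
\begin{equation}\label{orth}
\int_{-\infty}^0\psi E\,d\tau=0.
\end{equation}
We shall prove that this integral is in fact negative.

\begin{lemma}\label{system}
We have
\begin{equation}\label{ZA}
Z'=A-E,\qquad(A+E)'=Z+2\beta E,
\end{equation}
and $A,Z,E=O(r^{2\beta+1})$. Moreover $R:=\phi'Z-\phi A$ is positive on $(-\infty,0]$.
\end{lemma}

\begin{proof}
By the equation,
\begin{align*}
Z'&=\frac12\int_0^\pi(u_\theta^2-u_\tau^2)_\theta\sin\theta\,d\theta-E=A-E,\\
A'&=-\int_0^\pi\big((u_\tau u_\theta)_\theta+r^{2\beta}f(u)u_\tau\big)\cos\theta\,d\theta=Z-r^{2\beta}\Phi'.
\end{align*}
This gives \eqref{ZA}. Clearly $E=O(r^{2\beta+1})$ and $A,Z=O(r^2)$. The better decay of $A$ and $Z$ follows by integrating from $-\infty$ the two identities
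\[
\big(r^{\mp1}(A+E\pm Z)\big)'=2(\beta\mp1)r^{\mp1}E.
\]
Next, $\phi'=\int\omega\,dm$ and $\Phi'=\int(f'(u)u_\tau+f(u)\omega)\,dm$. Therefore, by \eqref{phi},
\begin{align*}
R'&=r^{2\beta}\Big(\phi\Phi'-\phi'\Phi-Z\int f'(u)\,dm\Big)\\
&=r^{2\beta}\phi^2\big[\Cov(f'(u),u_\tau)+\Cov(f(u),\omega)\big],
\end{align*}
where the covariances refer to the probability measure $dm/\phi$. By Lemmas \ref{rays} and \ref{mlr}, the four functions involved are nonincreasing in $\theta$, and $f(u)$, $\omega$ are strictly decreasing. Chebyshev's inequality gives $R'>0$ for $\tau<0$. Since $R\to0$ at $-\infty$, the proof is complete.
\end{proof}

\begin{proposition}\label{prop2}
In case {\rm(A)}, inequality \eqref{onofri} holds strictly for every nonconstant function.
\end{proposition}

\begin{proof}
Otherwise the solution $u$ exists. We introduce
\[
K=r^{-\beta}(A+E+\beta Z),\qquad z=r^{-\beta}Z/\phi^2.
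\]
By Lemma \ref{system}, $z$ is bounded, $K\to0$ at $-\infty$, and
\begin{equation}\label{Kz}
K'=-(\beta^2-1)\phi^2z,\qquad\phi^2z'=-K-\frac{2R}{r^\beta\phi},\qquad z(0)=0.
\end{equation}

We claim that $K\le0$. If $\beta=1$, then $K\equiv0$. If $\beta>1$, suppose that $K$ has a positive maximum at some $\tau_1\le0$. Then $z(\tau_1)=0$, whether or not $\tau_1=0$, and $z'(\tau_1)<0$. So $z>0$ and $K'<0$ immediately to the left of $\tau_1$, which is impossible at a maximum.

Now let $\Gamma(\tau)=\int_{-\infty}^\tau r^\beta\phi\,(\psi\phi)'$. We have $\Gamma\ge0$, and by \eqref{psi}
\[
\big(r^\beta\psi\phi^2-2\Gamma\big)'=r^\beta\phi^2(\beta\psi-\psi')>0.
\]
Hence $2\Gamma<r^\beta\psi\phi^2$. The first identity in \eqref{ZA} can be written as $E=-\phi\,(Z/\phi)'-R/\phi$. We integrate by parts twice, with no boundary terms, and then use \eqref{Kz}:
\begin{align*}
\int_{-\infty}^0\psi E\,d\tau&=\int_{-\infty}^0\Big(\Gamma'z-\frac{\psi R}\phi\Big)d\tau=-\int_{-\infty}^0\Big(\Gamma z'+\frac{\psi R}\phi\Big)d\tau\\
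&=\int_{-\infty}^0\frac{\Gamma K}{\phi^2}\,d\tau-\int_{-\infty}^0\frac{R}{r^\beta\phi^3}\big(r^\beta\psi\phi^2-2\Gamma\big)\,d\tau<0.
\end{align*}
This contradicts \eqref{orth}.
\end{proof}

\section{The critical problem in the three--dimensional ball}

We turn to case (B), where $\Lambda=4\lambda$ and
\[
u_{\tau\tau}+u_\tau+\frac{(\sin\theta\,u_\theta)_\theta}{\sin\theta}+r^2f(u)=0.
\]
We now take $dm=v\sin^2\theta\,d\theta$, and we write $[h]=\int_0^\pi h\cos\theta\sin\theta\,d\theta$. Then $\int G'(u)\,dm=2[G(u)]$. We define $\phi$, $\Phi$ and $Z$ as in Section 3, with the new measure, and we set $H=\int u\,dm=[u^2]>0$. The boundary condition gives $\phi'(0)=H'(0)=Z(0)=0$.

\begin{lemma}
We have
\begin{equation}\label{KW}
\mathcal DH+\Lambda r^2H=4(Z'+2Z).
\end{equation}
\end{lemma}

\begin{proof}
Let $P=[u_\tau^2]$ and $M=[u_\theta^2]$. Using the equation and integrating by parts in $\theta$, we find
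\[
Z'=P-Z-r^2\Phi,\qquad(P-M)'=2Z-2P-r^2\Phi'.
\]
Hence $P-M+2Z+r^2\Phi$ is constant, and it vanishes at $-\infty$. It follows that $P+M=2Z'+4Z+3r^2\Phi$. The equation for $u^2$ then gives
\[
\mathcal DH=2(P+M)-2r^2[uf(u)]=4(Z'+2Z)+r^2\int\big(5f(u)-uf'(u)\big)dm,
\]
and $5f(u)-uf'(u)=-\Lambda u$.
\end{proof}

We multiply \eqref{KW} by $r\psi$ and integrate. By \eqref{psi} the left--hand side contributes nothing, and we are left with
\begin{equation}\label{orth3}
\int_{-\infty}^0r(\psi-\psi')Z\,d\tau=0.
\end{equation}
Since $\psi'<\psi$, the next lemma provides the contradiction.

\begin{lemma}\label{Zpos}
$Z>0$ on $(-\infty,0)$.
\end{lemma}

\begin{proof}
We divide the proof into three steps.

\emph{Step 1: differential inequalities.} Let $\langle\cdot\rangle_k$ denote the average with respect to $u^kdm$, and set
\[
a=\langle u\rangle_0=\frac H\phi,\quad z=\langle u^4\rangle_0,\quad g=\frac ZH=\Big\langle\frac{u_\tau}u\Big\rangle_1,\quad y=\frac{\phi'}\phi=\langle\omega\rangle_0,\quad\delta=\langle\omega\rangle_1-\langle\omega\rangle_0.
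\]
We have $(\log\langle u^k\rangle_0)'=k\langle u_\tau/u\rangle_k+\langle\omega\rangle_k-\langle\omega\rangle_0$. By Lemma \ref{mlr} and Chebyshev's inequality, $\langle u_\tau/u\rangle_k$ and $\langle\omega\rangle_k$ are strictly increasing in $k$. Thus, for $\tau<0$,
\begin{equation}\label{az}
\delta>0,\qquad\frac{a'}a=g+\delta,\qquad\frac{z'}z\ge4g+\delta.
\end{equation}
We also introduce
\[
\kappa=\frac{4\lambda}{r^2H}\int_{-\infty}^\tau r^4H,\quad X=y-1+\kappa,\quad\eta=\lambda r^2(z-1),\quad Y=(2+y)X+3\eta.
\]
Lemma \ref{rays} shows that $y\ge-\frac12$ and that $rH$ is increasing. Hence
\begin{equation}\label{kappa}
0<\kappa\le\tfrac43\lambda r^2.
\end{equation}
Multiplying \eqref{KW} by $r^2$ and integrating, we get $4g=H'/H-1+\kappa$, that is,
\begin{equation}\label{g}
3g=X+\delta.
\end{equation}
In particular $X(0)=0$, and it is enough to prove that $X>0$ for $\tau<0$.

The projection of the equation on $\cos\theta$ is $\mathcal D\phi=-\lambda r^2(5z-1)\phi$. As $\phi$ is a bounded positive solution, $y\to1$ at $-\infty$, so $X$ and $Y$ tend to $0$ there. Integrating this equation we also get
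\begin{equation}\label{Xint}
r^2\phi(\tau)X(\tau)=\lambda\int_{-\infty}^\tau e^{4t}\phi(t)\Big(4\frac{a(t)}{a(\tau)}+1-5z(t)\Big)dt.
\end{equation}
By the equation for $\phi$, \eqref{az} and \eqref{g},
\begin{align*}
y'&=(1-y)(2+y)-4\lambda r^2-5\eta,\\
\kappa'&=4\lambda r^2-\big(2+y+\tfrac13X+\tfrac43\delta\big)\kappa,\\
3\eta'&\ge6\eta+\lambda r^2z\,(4X+7\delta).
\end{align*}
Using $\kappa=X+1-y$ and $\lambda r^2z=\eta+\lambda r^2$, we can combine these into
\begin{align}
3X'&=(4+2y-\kappa)X-4\delta\kappa-5Y,\label{X}\\
3Y'&\ge-(4+5y+X)Y+\delta\,\big(21\lambda r^2z-4(2+y)\kappa\big).\label{Y}
\end{align}

\emph{Step 2: there is no $\tau_1<0$ with $X(\tau_1)\le0$ and $Y(\tau_1)>0$.} At a point where $X\le0$ and $Y>0$ we have $y<1$ and $z>1$. By \eqref{kappa}, the last bracket in \eqref{Y} is then larger than $5\lambda r^2$.

Suppose that $\tau_1$ exists. As long as $Y$ stays positive, \eqref{X} forces $X<0$ to the right of $\tau_1$. Then \eqref{Y} gives $3Y'\ge-(4+5y+X)Y$, so $Y$ cannot reach zero. Hence $Y>0$ on $[\tau_1,0]$ and $X(0)<0$, a contradiction.

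\emph{Step 3: conclusion.} We first check that $X>0$ near $-\infty$, where $a\to u(0)$ and $z\to u(0)^4$. If $u(0)<1$, this is immediate from \eqref{Xint}. If $u(0)\ge1$, the last bracket in \eqref{Y} is positive near $-\infty$, by \eqref{kappa}. Since $Y\to0$ and $4+5y+X\to9$, integration of \eqref{Y} from $-\infty$ gives $Y>0$ there. Step 2 then gives $X>0$.

Suppose now that $X$ has a first zero $\tau_1<0$. On $(-\infty,\tau_1)$ we have $g>0$ by \eqref{g}, so $a$ and $z/a$ are strictly increasing by \eqref{az}. If $z(\tau_1)\le1$, then
\[
z(t)\le\frac{z(t)}{z(\tau_1)}<\frac{a(t)}{a(\tau_1)}<1\qquad\text{for }t<\tau_1,
\]
and \eqref{Xint} gives $X(\tau_1)>0$, which is false. So $z(\tau_1)>1$ and $Y(\tau_1)=3\eta(\tau_1)>0$. This is excluded by Step 2.
\end{proof}

Lemma \ref{Zpos} is incompatible with \eqref{orth3}, so we have proved the following result.

\begin{proposition}\label{prop3}
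In case {\rm(B)}, inequality \eqref{sobolev} with $p=6$ holds strictly for every nonconstant function.
\end{proposition}

\section{Lower exponents and the threshold for symmetry breaking}

Interpolation by H\"older's inequality would not preserve the optimal constant. We compare instead the nonlinearities themselves, after normalizing them so that they agree to high order at the constant solution. For $q>1$ and $t\ge-q$ let
\[
F_q(t)=\frac{q^2}{q-1}\left(\frac{s^{q+1}-1}{q+1}-\frac{s^2-1}2\right),\qquad s=1+\frac tq,
\]
and let $F_\infty(t)=e^t-1-t$.

\begin{lemma}\label{compare}
If $1<q<\bar q\le\infty$, then $F_q(t)<F_{\bar q}(t)$ for all $t\ge-q$, $t\ne0$.
\end{lemma}

\begin{proof}
Let $D=F_{\bar q}-F_q$. We have $F_q''=(qs^{q-1}-1)/(q-1)$ and $F_q'''=s^{q-2}$. Thus $D$, $D'$, $D''$ and $D'''$ vanish at $0$, and
\[
D''(-q)\ge\frac1{q-1}-\frac1{\bar q-1}>0,\qquad\frac d{dt}\log\frac{F_{\bar q}'''}{F_q'''}=\frac{\bar q-q}{\bar q+t}\cdot\frac{t+2}{q+t},
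\]
with the obvious limits if $\bar q=\infty$. Hence there is $t_0\in[-q,0)$ such that $D'''$ is positive on $(-q,t_0)$, negative on $(t_0,0)$ and positive on $(0,\infty)$. It follows that $D''>0$ except at $0$, and the lemma is proved.
\end{proof}

We can now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorems \ref{exp} and \ref{sob}]
Inequality \eqref{onofri}, inequality \eqref{sobolev} for $N=3$, $p=6$, and their equality cases are Propositions \ref{prop2} and \ref{prop3}. Put $\mathcal E(U)=\frac1{\gamma^*}\int_B|\nabla U|^2dx$. Let $\bar q=\infty$ in case (A) and $\bar q=5$ in case (B). The two propositions imply that
\begin{equation}\label{parent}
\int_BF_{\bar q}(U)\,d\mu\le\frac12\mathcal E(U),
\end{equation}
provided that $\int_Be^Ud\mu=1$ in case (A), and that $U\ge-5$ and $\|1+U/5\|_6=1$ in case (B).

Let $q=p-1<\bar q$. Suppose that a nonconstant function $u$ fails to satisfy \eqref{sobolev} strictly. We may assume that $u\ge0$ and $\|u\|_p=1$, so that $(q-1)\mathcal E(u)+\|u\|_2^2\le1$. For $t\ge0$ the function $U_t=q(tu-1)$ satisfies
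\[
\frac12\mathcal E(U_t)-\int_BF_q(U_t)\,d\mu\le\frac{q^2}{q-1}\left(\frac{t^2-1}2-\frac{t^p-1}p\right)\le0.
\]
By continuity, some $U_t$ with $t>0$ has the normalization required in \eqref{parent}. For this $t$, Lemma \ref{compare} gives $\frac12\mathcal E(U_t)<\int_BF_{\bar q}(U_t)\,d\mu$, a contradiction. This proves \eqref{sobolev}. Dividing by $p-2$ and letting $p\to2$ we obtain \eqref{lsi}.

Finally, let $\varphi$ be an eigenfunction for $\Lambda$. Insert $\varepsilon\varphi$ in \eqref{onofri}, and $1+\varepsilon\varphi$ in \eqref{sobolev} and \eqref{lsi}. In each case the ratio of the two sides tends to $1$ as $\varepsilon\to0$, so the constants are optimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\gamma\le\gamma^*$, or $\lambda\le\Lambda/(p-2)$, Theorems \ref{exp} and \ref{sob} show that the only maximizers are constant. Above these values the constants are not maximizers, by the optimality of \eqref{onofri} and \eqref{sobolev}. By Lemma \ref{radial}, no other radial function is a maximizer.
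\end{proof}

\begin{remark}
The transition in \eqref{P} is continuous. As $\gamma\downarrow\gamma^*$, the normalized maximizers are bounded in $H^1(B)$, and their weak limits are maximizers for $\gamma^*$. By Theorem \ref{exp} and equation \eqref{mf}, they converge strongly to $0$.
\end{remark}

\begin{remark}
Two questions are left open. First, our arguments use monotonicity in $\theta$, so they do not show that $0$ is the only solution of \eqref{mf} for $\gamma\le\gamma^*$. Second, we do not know whether Theorem \ref{sob} holds in the unit ball of $\R^N$ for $N\ge4$, where the proof of Lemma \ref{rays} does not apply.
\end{remark}

\end{document}
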